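\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\UH}{\mathrm{UH}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Disc}{\mathrm{Disc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
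\newtheorem{remark}[theorem]{Remark}

\title{On the wild monodromies and the conductors
of families of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the monodromy of sch\"on hypersurfaces and complete
intersections over a local field, in every dimension and every
residue characteristic. We prove that the Swan conductor of such a
hypersurface is the valuation of its principal $A$-determinant minus
a volume attached to its Newton polyhedron. We also determine the
Jordan normal form of the monodromy on the invariants of wild inertia
in the vanishing cohomology. Together these results give the local
$L$-factor and a closed formula for the Artin conductor, an analogue
of Ogg's formula in all dimensions.
\end{abstract}

\section{Introduction}\label{sec:1}

A variety over a local field $K$ is the arithmetic counterpart of a
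family over a punctured disk, with the inertia group in the role of
the monodromy. For complex families of sch\"on hypersurfaces,
Stapledon \cite{Stap} and Saito--Takeuchi \cite{ST} read off Jordan
normal forms of the monodromy from a Newton polyhedron. The orders of
the eigenvalues divide the denominators of the slopes of this
polyhedron. If the residue characteristic $p$ of $K$ divides one of
these denominators, the monodromy becomes wild. Then a new invariant,
the Swan conductor, is needed to write down the conductor of the
$L$-function, and the polyhedron does not determine it.

For curves, Dokchitser \cite{Do} described the invariants of wild
inertia in terms of the polyhedron. The remaining part of the
cohomology and the higher-dimensional case are not treated there.
Explicit formulas for wild conductors are known for elliptic curves
\cite{Ogg}, \cite{Sa} and for cyclic covers of the line of degree
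prime to $p$ \cite{DDMM}, \cite{OSS}. In general there is the formula
of Bloch \cite{Bl} and Kato--Saito \cite{KaSa}, which expresses the
conductor by a localized Chern class on a regular model. Our aim is
to evaluate this class for all sch\"on families, and to carry the
description of Jordan normal forms in \cite{ST} over to every residue
characteristic.

To state the results, let $K$ be a non-archimedean local field with
valuation $v$, ring of integers $\OO$, uniformizer $\pi$ and residue
field $k$ of characteristic $p$. Let $I\supset I^w$ be its inertia and
wild inertia groups. Cohomology always means \'etale cohomology over
an algebraic closure with coefficients in $\Ql$, $\ell\ne p$. Let
\[ f=\sum_{u\in\ZZ^n}a_ux^u\in K[x_1^{\pm},\dots,x_n^{\pm}] \]
have a Newton polytope $P$ of dimension $n\geq1$, and set
$Y=f^{-1}(0)\subset\Gm^n$. As in \cite{ST}, let
$\UH_f\subset\RR^{n+1}$ be the convex hull of the half lines
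$\{(u,s)\mid s\geq v(a_u)\}$. Its lower boundary is the graph of a
convex function $\nu\colon P\to\RR$. Its compact faces $\widetilde F$
project to the cells $F$ of a subdivision $\cS$ of $P$. We count
$\emptyset$ as a cell and as a face, of dimension $-1$. For
$F\neq\emptyset$ let $m_F$ be the least common denominator of the
values of the affine extension of $\nu|_F$ on
$\mathrm{Aff}(F)\cap\ZZ^n$, and put
\[ \mathrm{in}_F f=\sum_{(u,j)\in\widetilde F\cap\ZZ^{n+1}}
\overline{a_u\pi^{-j}}\;x^ut^j\in k[x^{\pm},t^{\pm}]. \]
For a non-empty face $Q\prec P$ put $f_Q=\sum_{u\in Q}a_ux^u$.

\begin{definition}\label{def:schon}
We call $f$ sch\"on if
\begin{enumerate}
\item[(a)] the scheme $\{\mathrm{in}_Ff=0\}\subset\Gm^{n+1}$ is smooth
over $k$ for every cell $F\ne\emptyset$;
\item[(b)] the scheme $\{f_Q=0\}\subset\Gm^n$ is smooth over $K$ for
every face $Q\ne\emptyset$.
\end{enumerate}
\end{definition}

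Condition (a) is the higher-dimensional form of the
$\Delta_v$-regularity of \cite{Do}. It implies (b) if
$\mathrm{char}\,K=0$ (see Lemma \ref{lem:model}). It is important to
keep the variable $t$. For instance, $y^2-x^3-\pi$ satisfies (a) also
for $p=2$ and $p=3$.

Let $R_m$ be the $K$-vector space with basis $x^u$
($u\in mP\cap\ZZ^n$). By (b), the Koszul complex
\begin{equation}\label{eq:koszul}
0\to R_{m-n-1}\otimes{\textstyle\bigwedge^{n+1}}K^{n+1}\to\cdots\to
R_{m-1}\otimes K^{n+1}\to R_m\to0
\end{equation}
of $f,x_1\partial_1f,\dots,x_n\partial_nf$ is exact for $m\gg0$. Its
determinant $E(f)\in K^*$ in the monomial bases, defined up to sign,
is the resultant of these $n+1$ polynomials. If
$A\subset P\cap\ZZ^n$ contains the support of $f$ and affinely
generates $\ZZ^n$, it is the principal $A$-determinant $E_A(f)$ of
Gelfand--Kapranov--Zelevinsky \cite[Chapter 10]{GKZ}. We set
\[ \delta(f)=v\bigl(E(f)\bigr)-(n+1)!\int_P\nu(u)\,du. \]

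\begin{theorem}\label{th:swan}
Assume that $f$ is sch\"on. Then $H^j_c(Y)$ is unramified for
$j\neq n-1$, and the Swan conductor in the middle degree is
\[ \Sw\,H^{n-1}_c(Y)=\delta(f). \]
\end{theorem}

No assumption is made on $p$, on the ramification of $K$, or on the
locus where the family fails to be log smooth. One consequence is an
arithmetic meaning for the vertex coefficients
$\prod\Vol(\Delta)^{\Vol(\Delta)}$ of $E_A$ found in \cite{GKZ}: their
valuations bound the generic Swan conductor (Corollary
\ref{cor:generic}).

Next let $\overline Y$ be the closure of $Y$ in the projective toric
variety $X_P$ of $P$, and consider the vanishing cohomology
\[ H(f)=\mathrm{Coker}\bigl(IH^{n-1}(X_P)\to IH^{n-1}(\overline Y)\bigr). \]
For $n=2$ this is $H^1$ of the smooth complete curve. For $X_P=\PP^n$
it is the primitive cohomology. Let $\Vol$ denote the normalized
lattice volume of a polytope in its affine span, and put
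$\Vol(\emptyset)=m_\emptyset=1$. With the polynomials $g$ and $l_P$
recalled in Section \ref{sec:poly}, we define for $d\geq1$
\begin{align*}
c_d(F)&=\sum_{G\prec F,\ d\mid m_G}(-1)^{\dim F-\dim G}\,
g([G,F]^*;1)\,\frac{\Vol(G)}{m_G},\\
\Theta_d(s)&=\sum_{F\in\cS}c_d(F)\,s^{\dim F+1}\,l_P(\cS,F;s^2).
\end{align*}

\begin{theorem}\label{th:jordan}
Assume that $f$ is sch\"on. Let $\chi$ be a character of $I/I^w$ of
finite order $d$. Then for $m\geq1$ the number of Jordan blocks of size
$m$ of the monodromy on the generalized $\chi$-eigenspace of $H(f)$ is
the coefficient of $s^{n+2-m}$ in $(1-s^2)\Theta_d(s)$.
\end{theorem}

Thus the formula of \cite{Stap} and \cite{ST} survives for all
eigenvalues of order prime to $p$, even when the family is wild.
Theorem \ref{th:tame} below also gives the Frobenius eigenvalues, and
hence the local $L$-factor.

For a face $Q$ we divide $f_Q$ by a monomial and regard it as a Laurent
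polynomial in $\dim Q$ variables. It is sch\"on if $f$ is. We put
$\delta(f_Q)=0$ if $\dim Q\leq0$.

\begin{theorem}\label{th:artin}
Assume that $f$ is sch\"on, and let $\theta_j$ be the coefficient of
$s^j$ in $\Theta_1(s)$. Then the Artin conductor
$\dim H(f)-\dim H(f)^I+\Sw\,H(f)$ is equal to
\[ \sum_{Q\prec P}(-1)^{n-\dim Q}\,g([Q,P]^*;1)\,
\bigl(\Vol(Q)+\delta(f_Q)\bigr)-\theta_n-\theta_{n+1}. \]
\end{theorem}

Our proofs use the toric model of \cite{ST} and \cite{Do}. The point
is that the ambient toric scheme is always log smooth over $\OO$, with
trivial logarithmic cotangent bundle, even when the hypersurface in it
is not log smooth. This turns the class of Kato--Saito into the Euler
characteristic of an integral form of \eqref{eq:koszul}. The integral
of $\nu$ measures the difference between two lattices; it is, up to
sign, a local toric height in the sense of \cite{BPS}. For Theorem
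\ref{th:jordan} we use the intersection cohomology method of
Denef--Loeser \cite{DL} and Batyrev--Borisov \cite{BB}, the
combinatorics of Stanley \cite{Stan} and Katz--Stapledon \cite{KaSt},
and Scholze's weight-monodromy theorem \cite{Sch}. Projective
hypersurfaces and complete intersections are treated in Section
\ref{sec:5}.

These results fall short of a description of the whole Galois
representation. On the complement of the $I^w$-invariants we obtain the
dimension and the conductor, but neither the individual ramification
breaks nor the Jordan blocks. We do not treat families that are not
sch\"on.

\section{Preliminary notions and results}\label{sec:2}

\subsection{The conductor formula of Kato and Saito}

For a variety $U$ over $K$ put $\Sw(U)=\sum_j(-1)^j\Sw\,H^j_c(U)$. This
number is additive for stratifications.

Let $Z$ be a regular, flat, projective $\OO$-scheme of pure dimension
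$d$. Assume that $Z_K$ is smooth and that the reduced special fiber is
a divisor with simple normal crossings. Give $Z$ and $\mathrm{Spec}\,\OO$
the log structures defined by their special fibers, and let $\Omega_Z$
be the sheaf of relative logarithmic differentials. It is locally free
of rank $d-1$ on $Z_K$. Hence it has a localized Chern class
$c_d^{\rm loc}(\Omega_Z)\cap[Z]$, a zero-cycle class on the special
fiber \cite{Bl}.

\begin{theorem}[{\cite[Theorem 6.2.5]{KaSa}}]\label{th:KS}
We have
$\Sw(Z_K)=(-1)^{d-1}\deg\bigl(c_d^{\rm loc}(\Omega_Z)\cap[Z]\bigr)$.
\end{theorem}

Let $C$ be a bounded complex of coherent sheaves on a projective
$\OO$-scheme which is exact on the generic fiber. We write $\eu(C)$ for
the alternating sum of the lengths of its hypercohomology groups. We
shall use Theorem \ref{th:KS} in the following form.

\begin{lemma}\label{lem:KS}
Let $0\to\cN\xrightarrow{s}\cE\to\Omega_Z\to0$ be exact, with $\cN$ and
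$\cE$ locally free of ranks $1$ and $d$. Let $C$ be the complex with
$\bigwedge^j\cE\otimes\cN^{-j}$ in degree $j$ and differential
$s\wedge$. Then $\Sw(Z_K)=-\eu(C\otimes\mathcal G)$ for every line
bundle $\mathcal G$ on $Z$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the Koszul complex with
$\bigwedge^j(\cE^\vee\otimes\cN)$ in degree $-j$. Then $C$ is the tensor
product of $\mathcal K[-d]$ with a line bundle. So it suffices to show
that $\eu(\mathcal K\otimes\mathcal G)$ is the degree of the localized
Chern class for every $\mathcal G$.

Let $\rho\colon Z'\to Z$ be the blow-up of the zero scheme of $s$,
which is supported in the special fiber, and let $D$ be the exceptional
divisor. On $Z'$ the map $s$ factors through a subbundle
$\cN(D)\subset\cE$, with quotient $\cE'$ of rank $d-1$. Thus the complex
$[\cN\to\cE]$ is an extension of $\cE'$ by $[\cN\to\cN(D)]$. By the
Whitney formula, the degree in question is that of
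\[ \sum_i(-1)^ic_{d-1-i}(\cE')\,c_1(\cN)^i\cap[D]
=c_{d-1}(\cE'\otimes\cN^{-1})\cap[D]. \]
On the other hand, the cohomology sheaves of $\rho^*\mathcal K$ are the
sheaves $\bigwedge^j(\cE'^\vee\otimes\cN)|_D$. Riemann--Roch on the
components of $D$ shows that $\eu(\rho^*(\mathcal K\otimes\mathcal G))$
is the same degree.

Finally, the cone of $\OO_Z\to R\rho_*\OO_{Z'}$ is supported in the
special fiber, which has dimension $d-1$. The Chern character of
$\mathcal K$ starts in degree $d$. By Riemann--Roch again, the cone
contributes nothing, and
$\eu(\rho^*(\mathcal K\otimes\mathcal G))=\eu(\mathcal K\otimes\mathcal G)$.
\end{proof}

\subsection{Polynomials attached to subdivisions}\label{sec:poly}

We follow \cite{Stan} and \cite{KaSt}. For faces $G\prec F$ of a
polytope let $[G,F]$ be the interval in the face poset. Put
$g([F,F];t)=1$. For $G\neq F$ let $g([G,F];t)$ be the unique polynomial
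of degree less than $(\dim F-\dim G)/2$ such that
\begin{equation}\label{eq:g}
t^{\dim F-\dim G}g([G,F];t^{-1})
=\sum_{G\prec B\prec F}g([G,B];t)(t-1)^{\dim F-\dim B}.
\end{equation}
The same recursion for the opposite poset defines $g([G,F]^*;t)$. By
\cite[Corollary 8.3]{Stan}, for $G\neq F$ we have
\begin{equation}\label{eq:inv}
\sum_{G\prec B\prec F}(-1)^{\dim B-\dim G}g([G,B]^*;t)\,g([B,F];t)=0.
\end{equation}
For a face $Q\prec P$ and a cell $G\subset Q$ define $h_Q(G;t)$ by
\begin{equation}\label{eq:h}
t^{\dim Q-\dim G}h_Q(G;t^{-1})
=\sum_{G\prec F\subset Q}g([G,F];t)(t-1)^{\dim Q-\dim F},
\end{equation}
where $F$ runs over cells. The local $h$-polynomial of $G$ is
\[ l_P(\cS,G;t)=\sum_{G\subset Q\prec P}(-1)^{n-\dim Q}\,
h_Q(G;t)\,g([Q,P]^*;t). \]
Write $F\Subset Q$ if $Q$ is the smallest face of $P$ containing the
cell $F$. Then
\begin{equation}\label{eq:hint}
h_Q(G;t)=\sum_{G\prec B\Subset Q}g([G,B];t)(t-1)^{\dim Q-\dim B}.
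\end{equation}
Indeed, replace $t$ by $t^{-1}$ in \eqref{eq:h} and insert
\eqref{eq:g}. The term of a cell $B\subset Q$ then appears with the
factor $\sum_{B\prec F\subset Q}(-1)^{\dim Q-\dim F}$. This is $1$ if
$B\Subset Q$ and $0$ otherwise.

\subsection{Non-degenerate hypersurfaces over a field}

Let the ground field be $K$ or $k$. Let $\varphi$ be a Laurent
polynomial on a split torus of dimension $r$, with Newton polytope
$\Delta$ of dimension $r$. For $\emptyset\neq G\prec\Delta$ let $T_G$ be
the corresponding orbit of the toric variety $X_\Delta$, and let
$Z_G\subset T_G$ be the zero scheme of $\varphi_G$. Assume that
$\varphi$ is non-degenerate, that is, all $Z_G$ are smooth. Let
$\overline Z\subset X_\Delta$ be the closure of $Z_\Delta$, and let $H$ be
the cokernel of $IH^{r-1}(X_\Delta)\to IH^{r-1}(\overline Z)$.

In the Grothendieck ring of Galois representations write
$[U]=\sum_j(-1)^j[H^j_c(U)]$ and $\LL=[\Ql(-1)]$. Put
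\begin{equation}\label{eq:e}
e(G)=(-1)^{\dim G+1}\bigl(\LL[Z_G]-(\LL-1)^{\dim G}\bigr),
\qquad e(\emptyset)=1.
\end{equation}
By the Euler characteristic formula of
Bernstein--Khovanskii--Kouchnirenko, which holds in every
characteristic \cite{DL}, the virtual dimension of $e(G)$ is the
normalized volume of $G$. The next lemma is essentially contained in
\cite{DK}, \cite{DL} and \cite{BB}.

\begin{lemma}\label{lem:IH}
\begin{enumerate}
\item[(i)] We have $H^j_c(Z_\Delta)=0$ for $j<r-1$, and
$H^j_c(Z_\Delta)\simeq H^{j+2}_c(T_\Delta)(1)$ for $j>r-1$.
\item[(ii)] We have
$\LL[H]=\sum_{G\prec\Delta}(-1)^{r-\dim G}e(G)\,g([G,\Delta]^*;\LL)$.
This identity is equivariant for any finite group acting by
translations which preserve $Z_\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i\colon\overline Z\to X_\Delta$ be the inclusion. Let $\mathcal P$
be either the extension by zero of $\Ql[r]$ from $T_\Delta$ or the
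intersection complex of $X_\Delta$. Both are perverse. Since
$\overline Z$ is transversal to the orbits, we have
$i^!\mathcal P=i^*\mathcal P(-1)[-2]$, and the intersection complex of
$X_\Delta$ restricts to that of $\overline Z$ up to a shift. The variety
$X_\Delta\setminus\overline Z$ is affine, and so is $Z_\Delta$. Artin's
vanishing theorem now gives (i). It also shows that
$IH^j(X_\Delta)\to IH^j(\overline Z)$ is bijective for $j<r-1$ and
injective for $j=r-1$, and that
$IH^j(\overline Z)\simeq IH^{j+2}(X_\Delta)(1)$ for $j>r-1$.

We recall the following from \cite{DL} and \cite{Fi}. Along $T_G$ the
cohomology sheaves of the unshifted intersection complex are constant
Tate sheaves, of total class $g([G,\Delta]^*;\LL)$. The odd intersection
cohomology of $X_\Delta$ vanishes, and $[IH^{2j}(X_\Delta)]=h_j\LL^j$,
where $h_j=h_{r-j}$ and
$\sum_{j\leq r/2}(h_j-h_{j-1})t^j=g([\emptyset,\Delta]^*;t)$. Hence
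\begin{align*}
\sum_{G\neq\emptyset}(-1)^{\dim G+1}e(G)\,g([G,\Delta]^*;\LL)
&=\LL[IH^*(\overline Z)]-[IH^*(X_\Delta)]\\
&=(-1)^{r-1}\LL[H]-g([\emptyset,\Delta]^*;\LL),
\end{align*}
which is (ii). The torus and the stabilizers of its orbits are
connected. So translations act trivially on $IH^*(X_\Delta)$ and on the
constant sheaves above, and the identity is equivariant.
\end{proof}

\section{Swan conductors of families of hypersurfaces in algebraic
tori}\label{sec:3}

In this section and the next, $f$ is sch\"on. The dual fan of $\UH_f$
has support $\RR^n\times\RR_{\geq0}$. Choose a smooth projective
subdivision $\Sigma$ of it. We call a cone horizontal if it lies in
$\RR^n\times\{0\}$, and a ray vertical if it is not horizontal. The toric
scheme $\widetilde X$ of $\Sigma$ over $\OO$ is projective over
$\mathrm{Spec}\,\OO[t]$. Let $X\subset\widetilde X$ be the subscheme
$t=\pi$.

Consider a maximal cone, and let $b_1,\dots,b_{n+1}\geq0$ be the last
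coordinates of its primitive generators. It gives the chart
\begin{equation}\label{eq:chart}
\mathrm{Spec}\,\OO[\xi_1,\dots,\xi_{n+1}]/
(\xi_1^{b_1}\cdots\xi_{n+1}^{b_{n+1}}-\pi)
\end{equation}
of $X$. Since the generators form a basis of $\ZZ^{n+1}$, we have
$\gcd(b_1,\dots,b_{n+1})=1$.

The scheme $X$ is regular, flat and projective, of dimension $n+1$. Its
generic fiber is a smooth projective toric variety. Its special fiber
is the union of the tori $T_\sigma$ over $k$, of dimension
$n+1-\dim\sigma$, attached to the non-horizontal cones $\sigma$. For a
horizontal cone $\tau$ let $X_\tau\subset X$ be the intersection of the
divisors $\xi_i=0$ attached to the rays of $\tau$. In particular
$X_0=X$.

Let $L$ be the sheaf generated by the functions $\pi^jx^u$ with
$(u,j)\in\UH_f\cap\ZZ^{n+1}$. On each chart it is generated by the
monomial of one vertex, so it is a line bundle. The polynomials $f$ and
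$x_i\partial_if$ are global sections of $L$. Let $\cY\subset X$ be the
zero scheme of the section $f$, and put $\cY_\tau=\cY\cap X_\tau$.

\begin{lemma}\label{lem:model}
Each non-empty $\cY_\tau$ satisfies the hypotheses of Theorem
\ref{th:KS} with $d=n-\dim\tau$. The log structure defined by its special
fiber is the restriction of the one defined by the special fiber of
$X_\tau$.
\end{lemma}

\begin{proof}
A non-horizontal cone $\sigma$ supports a compact face $\widetilde F$.
The restriction of the section $f$ to $T_\sigma$ is $\mathrm{in}_Ff$
divided by a monomial. By (a), $W_\sigma=\cY\cap T_\sigma$ is a smooth,
possibly empty, divisor in $T_\sigma$. Near $T_\sigma$ the ideal of
$T_\sigma$ in $X$ is generated by the coordinates $\xi_i$ of the rays of
$\sigma$. So at a point of $W_\sigma$ these $\xi_i$ and a local equation
of $\cY$ are part of a regular system of parameters.

As $\pi$ is a monomial in the $\xi_i$, this proves regularity, flatness,
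the normal crossing property and the assertion on log structures along
the special fiber. By properness, $\cY_\tau$ is regular everywhere. By (b)
the generic fiber of $\cY$ is transversal to all orbits, so that of
$\cY_\tau$ is smooth. In characteristic zero this smoothness already
follows from regularity, and therefore (a) implies (b).
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{th:swan}}]
The first assertion follows from Lemma \ref{lem:IH} (i). It remains to
show that $\Sw(Y)=(-1)^{n-1}\delta(f)$.

\medskip\noindent{\it Step 1: the closed strata.}
Let $\Omega_\tau$ be the sheaf of relative logarithmic differentials of
$X_\tau$, with poles only along the special fiber. On the chart
\eqref{eq:chart} it is generated by the $d\log\xi_i$ with $b_i>0$ and by
the $d\xi_i$ for the horizontal rays not in $\tau$. The only relation is
$\sum b_i\,d\log\xi_i=0$. Since $\gcd(b_i)=1$, the sheaf $\Omega_\tau$ is
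locally free of rank $n-\dim\tau$, whatever $p$ is. By Lemma
\ref{lem:model} we have the conormal sequence
\[ 0\to L^{-1}|_{\cY_\tau}\xrightarrow{df}\Omega_\tau|_{\cY_\tau}
\to\Omega_{\cY_\tau}\to0. \]
It is exact on the left because it is so on the generic fiber. Let
$C_\tau$ be the complex
$(\bigwedge^j\Omega_\tau\otimes L^j|_{\cY_\tau},\,df\wedge)$. By Lemma
\ref{lem:KS}, for every integer $a$ we have
\begin{equation}\label{eq:stratum}
\Sw(\cY_{\tau,K})=-\eu(C_\tau\otimes L^a).
\end{equation}

\medskip\noindent{\it Step 2: the open stratum.}
Let $\Omega\supset\Omega_0$ be the sheaf obtained by allowing logarithmic
poles along the horizontal divisors too. It is free, with basis
$d\log x_1,\dots,d\log x_n$. Let $C$ be the complex
$(\bigwedge^j\Omega\otimes L^j|_{\cY},\,df\wedge)$.

Filter $\bigwedge^j\Omega$ by the number $r$ of horizontal logarithmic
poles. By taking residues, the $r$-th graded piece is identified with
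$\bigoplus_{\dim\tau=r}\bigwedge^{j-r}\Omega_\tau$. The section $f$ is not
a zero divisor on any $X_\tau$, so the corresponding short exact
sequences stay exact on $\cY$. The form $df$ has no horizontal pole, so
$df\wedge$ respects the filtration. Hence $C$ is a successive extension
of the complexes $C_\tau[-\dim\tau]$. By inclusion and exclusion and
\eqref{eq:stratum},
\[ \Sw(Y)=\sum_\tau(-1)^{\dim\tau}\Sw(\cY_{\tau,K})=-\eu(C\otimes L^a). \]

On $\cY$ we have $df=\sum_i(x_i\partial_if)\,d\log x_i$. Let $\mathcal K$
be the Koszul complex on $X$ of the sections
$f,x_1\partial_1f,\dots,x_n\partial_nf$, with
$L^{-j}\otimes\bigwedge^j\OO^{n+1}$ in degree $-j$. Since
$[L^{-1}\xrightarrow{f}\OO_X]$ resolves $\OO_{\cY}$, the complex $C$ is
quasi-isomorphic to $\mathcal K\otimes L^n[-n]$. We obtain, for all $m$,
\begin{equation}\label{eq:SwK}
\Sw(Y)=(-1)^{n-1}\eu(\mathcal K\otimes L^m).
\end{equation}

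\medskip\noindent{\it Step 3: the determinant.}
The bundle $L$ is the restriction of a globally generated toric line
bundle on $\widetilde X$, and $\Sigma$ has convex support. By Demazure's
vanishing theorem, its $m$-th power has no higher cohomology for $m>0$.
Its sections have as an $\OO$-basis the monomials with exponents in
$m\UH_f$, and so they form a free $\OO[t]$-module. Dividing by $t-\pi$,
we find that $H^i(X,L^m)=0$ for $i>0$ and that
\[ S_m:=H^0(X,L^m)=\bigoplus_{u\in mP\cap\ZZ^n}
\pi^{\lceil m\nu(u/m)\rceil}\,\OO\,x^u\ \subset R_m. \]
Hence for large $m$ the hypercohomology of $\mathcal K\otimes L^m$ is
computed by the complex of lattices $S_{m-j}\otimes\bigwedge^j\OO^{n+1}$
in \eqref{eq:koszul}.

For a generically exact bounded complex of finite free $\OO$-modules,
the alternating sum of the lengths of its cohomology groups is the
valuation of its determinant. Passing from the above bases of the
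lattices to the monomial bases, we get
\[ \eu(\mathcal K\otimes L^m)=v(E(f))
-\sum_{j=0}^{n+1}(-1)^j\binom{n+1}{j}\eta(m-j), \]
where $\eta(m)=\sum_{u\in mP\cap\ZZ^n}\lceil m\nu(u/m)\rceil$.

Choose an integer $c>\max\nu$ and consider the lattice polytope
$\widehat P=\{(u,s)\mid u\in P,\ \nu(u)\leq s\leq c\}$. Then
\[ \eta(m)=(mc+1)\,\#(mP\cap\ZZ^n)-\#(m\widehat P\cap\ZZ^{n+1}). \]
By Ehrhart's theorem $\eta$ is a polynomial of degree at most $n+1$, in
which $m^{n+1}$ has the coefficient $\int_P\nu$. Its $(n+1)$-st difference
is therefore $(n+1)!\int_P\nu$. Thus
$\eu(\mathcal K\otimes L^m)=\delta(f)$, and \eqref{eq:SwK} completes the
proof.
\end{proof}

\begin{remark}
We have not used that $k$ is finite. Theorem \ref{th:swan} holds for any
complete discretely valued field with perfect residue field.
\end{remark}

\begin{example}\label{ex:1}
(i) Let $p=2$ and $f=x^2+\pi^jx+\pi$ with $j\geq1$. Then
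$E(f)=\pm\pi(\pi^{2j}-4\pi)$ and $\delta(f)=\min\{2j-1,2v(2)\}$. The
polyhedron does not depend on $j$. So $E(f)$ cannot be removed from
Theorem \ref{th:swan}.

(ii) Let $\mathrm{char}\,K=0$ and $f=\sum_{i=0}^na_ix^{u_i}$, so that $P$ is
a simplex. Put $V=\Vol(P)$. Then $f$ is sch\"on if $p\nmid V/m_P$. The
resultant of the monomials $x^{u_i}$ is $\pm1$, and a linear change of
the $n+1$ polynomials multiplies it by the $V$-th power of the
determinant. Hence $E(f)=\pm(Va_0\cdots a_n)^V$ and
$\delta(f)=V\,v(V)$.
\end{example}

For generic coefficients the Swan conductor is a piecewise linear
function of their valuations, and it is bounded independently of them.

\begin{corollary}\label{cor:generic}
Let $\mathrm{char}\,K=0$. Assume that the support $A$ of the sch\"on
polynomial $f$ affinely generates $\ZZ^n$. Write
$E_A=\sum_\gamma e_\gamma a^\gamma$ with non-zero integers $e_\gamma$, and
put $w=(v(a_u))_{u\in A}$. If the residues of the $a_u\pi^{-w_u}$ lie
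outside a certain hypersurface depending on $w$, then
\[ \Sw\,H^{n-1}_c(Y)=\min_\gamma\bigl(v(e_\gamma)+\langle\gamma,w\rangle\bigr)
-\min_\gamma\langle\gamma,w\rangle
\leq\sum_{\Delta\in\mathcal T}\Vol(\Delta)\,v(\Vol(\Delta)). \]
Here $\mathcal T$ is any coherent triangulation whose secondary cone
contains $w$, and $\Delta$ runs over its maximal simplices.
\end{corollary}

\begin{proof}
Outside the zero set of the initial form of $E_A$, the valuation
$v(E_A(f))$ is the first minimum. By \cite[Chapter 10, Theorem 1.4]{GKZ},
the Newton polytope of $E_A$ is the secondary polytope, and the vertex
attached to $\mathcal T$ has the coefficient
$\pm\prod\Vol(\Delta)^{\Vol(\Delta)}$. The second minimum is attained at
this vertex and equals $(n+1)!\int_P\nu$ \cite[Chapter 7]{GKZ}. Now apply
Theorem \ref{th:swan}.
\end{proof}

\section{Tame monodromies and their Jordan normal forms}\label{sec:4}

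Fix a character $\chi$ of $I/I^w$ of finite order $d$. Then $p\nmid d$.
After an unramified extension we may assume that $\mu_d\subset K$. We
regard $\chi$ as a faithful character of
$\mu_d=\mathrm{Gal}(K(\pi^{1/d})/K)$.

For a Galois representation $V$ of $K$ let $V_\chi$ be the largest
subspace of $V\otimes\chi^{-1}$ on which $I$ acts unipotently. By
Grothendieck's monodromy theorem this is an exact functor. Let
$[V]_\chi$ be the formal sum of the Frobenius eigenvalues on $V_\chi$. It
lies in the group ring $\ZZ[\Ql^{\,*}]$, in which $1-\LL$ is not a zero
divisor. We put $\varepsilon=1$ if $d=1$ and $\varepsilon=0$ otherwise.

For a cell $F\ne\emptyset$ let $M_F\subset\ZZ^n$ be the lattice of vectors
parallel to $F$, and let $\nu_F\colon M_F\to\frac1{m_F}\ZZ$ be the linear
part of $\nu|_F$. Consider the sublattices
\[ M_F^1=\nu_F^{-1}(\ZZ)\ \subset\ M_F^d=\nu_F^{-1}(\tfrac1d\ZZ). \]
The map $u\mapsto(u,\nu_F(u))$ identifies $M_F^1$ with the lattice of
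vectors parallel to $\widetilde F$. So $\mathrm{in}_Ff$, divided by a
monomial, defines hypersurfaces
\[ W_F\subset\mathrm{Spec}\,k[M_F^1],\qquad
Z_F\subset\mathrm{Spec}\,k[M_F^d]. \]
The map $Z_F\to W_F$ is \'etale of degree $\gcd(d,m_F)$. By (a), $Z_F$ is
non-degenerate, and its boundary strata are the $Z_G$ with $G\prec F$.
The hypersurface for the full lattice $M_F$, which is the one used in
\cite{ST}, may be singular if $p\mid m_F$.

We let $\zeta\in\mu_d$ act on $k[M_F^d]$ by
$x^u\mapsto\zeta^{d\nu_F(u)}x^u$. For objects over $k$ the subscript
$\chi$ denotes the $\chi$-eigenspace of this action. If $d\nmid m_F$ the
action is not faithful, and then $[Z_F]_\chi=0$.

\begin{proposition}\label{prop:nearby}
We have $[Y]_\chi=\sum_{F\Subset P}[Z_F]_\chi\,(1-\LL)^{n-\dim F}$.
\end{proposition}

\begin{proof}
Let $\cL$ be the rank one sheaf on the generic fiber of $X$ defined by
$\chi^{-1}$. It is a Kummer sheaf of the function $t=\pi$. Let $j$ be the
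inclusion of the generic fiber of $\cY_\tau$. The complex
$R\Gamma(I,V\otimes\chi^{-1})$ is given by the monodromy operator
$N\colon V_\chi\to V_\chi(-1)$. By the Hochschild--Serre spectral sequence
and proper base change, $(1-\LL)[\cY_{\tau,K}]_\chi$ is therefore the class
of the cohomology of the special fiber with coefficients in $Rj_*\cL$.

We compute this class on each stratum $W_\sigma$ with $\tau\prec\sigma$.
Let $r(\sigma)\geq1$ be the number of vertical rays of $\sigma$. Suppose
first that $d\mid b_i$ for all rays of $\sigma$. Then $\cL$ extends to a
lisse sheaf near $W_\sigma$. By Lemma \ref{lem:model} and absolute purity
\cite{Fu},
\[ R^aj_*\cL|_{W_\sigma}=\cL\otimes{\textstyle\bigwedge^a}
\bigl(\Ql(-1)^{r(\sigma)}\bigr). \]
In this case let $\beta_\sigma$ be the class of $H^*_c(W_\sigma,\cL)$.
Otherwise $Rj_*\cL$ vanishes on $W_\sigma$, and we put $\beta_\sigma=0$.
Indeed, adjoin the $d$-th roots of the vertical coordinates of $\sigma$
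to a strict local ring. The result is regular, and by purity
$\mu_d^{r(\sigma)}$ acts trivially on the cohomology of its generic fiber,
whereas $\cL$ corresponds to a non-trivial character of this group.

In both cases $W_\sigma$ contributes $\beta_\sigma(1-\LL)^{r(\sigma)}$,
which does not depend on $\tau$. In the alternating sum over $\tau$, the
cones with a horizontal ray cancel. Hence
\begin{equation}\label{eq:sumsigma}
(1-\LL)[Y]_\chi=\sum_\sigma\beta_\sigma\,(1-\LL)^{\dim\sigma},
\end{equation}
where $\sigma\neq0$ runs over the cones all of whose rays are vertical.

Let such a cone $\sigma$ support $\widetilde F$. Then
$W_\sigma\simeq W_F\times\Gm^{\,c}$ with $c=n+1-\dim F-\dim\sigma$. The
sheaf $\cL$ is determined by the class of the exponent $(0,1)$ of $t$ in
$\ZZ^{n+1}/d\ZZ^{n+1}$. It extends over $W_\sigma$ and is trivial on the
factor $\Gm^{\,c}$ exactly when this class comes from $M_F^1$. That happens
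exactly when some $w\in M_F$ satisfies $\nu_F(w)\equiv1/d$ modulo $\ZZ$,
that is, when $d\mid m_F$. In this case $\cL$ is the Kummer sheaf of the
monomial with exponent $dw\in M_F^1$, whose $d$-th root defines the
covering $Z_F\to W_F$. A non-trivial Kummer sheaf on a torus has no
cohomology. So in all cases
$\beta_\sigma=[Z_F]_\chi(\LL-1)^c$, and the term of $\sigma$ in
\eqref{eq:sumsigma} is $(-1)^c[Z_F]_\chi(1-\LL)^{n+1-\dim F}$.

It remains to add the signs $(-1)^c$ for a fixed $F$. Let $\Pi$ be the
slice at height one of the cone dual to $\widetilde F$. It is a polyhedron
of dimension $n-\dim F$ which contains no line, and $\Sigma$ subdivides
it. Our cones correspond to the bounded cells not contained in
$\partial\Pi$, and $c$ is the codimension of the cell. Both $\Pi$ and
$\partial\Pi$ retract by deformation onto the unions of their bounded
cells. So the sum of the signs is $(-1)^{\dim\Pi}$ times the Euler
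characteristic of the pair $(\Pi,\partial\Pi)$. If $F\Subset P$, then $\Pi$
is bounded and the sum is $1$. Otherwise $\Pi$ and $\partial\Pi$ are both
contractible and the sum is $0$. Dividing by $1-\LL$ gives the result.
\end{proof}

Let $H(F)$ be the vanishing cohomology of $Z_F$ in the sense of Lemma
\ref{lem:IH}. By Gabber's theorem \cite{BBD} it is pure of weight
$\dim F-1$. Put $u_\chi(F)=\LL[H(F)]_\chi$ and
$u_\chi(\emptyset)=\varepsilon$.

\begin{theorem}\label{th:tame}
We have
\[ \LL\,[H(f)]_\chi=\sum_{F\in\cS}u_\chi(F)\,l_P(\cS,F;\LL). \]
The class $u_\chi(F)$ is pure of weight $\dim F+1$ and has dimension
$c_d(F)$.
\end{theorem}

\begin{proof}
For a cell $F$ let $e_\chi(F)$ be the $\chi$-part of the class
\eqref{eq:e} of $Z_F$. For a face $Q\prec P$ let $e^K_\chi(Q)$ be the
$\chi$-part of the class \eqref{eq:e} of the hypersurface $f_Q=0$ over
$K$. Both are equal to $\varepsilon$ for the empty set. Apply Proposition
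\ref{prop:nearby} to $f_Q$. Since
$\sum_{F\Subset Q}(-1)^{\dim Q-\dim F}=1$, we obtain
\[ e^K_\chi(Q)=\sum_{F\Subset Q}e_\chi(F)\,(\LL-1)^{\dim Q-\dim F}. \]
This holds trivially for $\dim Q\leq0$ as well. By Lemma \ref{lem:IH} (ii)
over $k$,
\begin{equation}\label{eq:u}
u_\chi(F)=\sum_{G\prec F}(-1)^{\dim F-\dim G}e_\chi(G)\,g([G,F]^*;\LL).
\end{equation}
By \eqref{eq:inv} it follows that
$e_\chi(F)=\sum_{G\prec F}u_\chi(G)\,g([G,F];\LL)$. We substitute this
and use \eqref{eq:hint} to get
\[ e^K_\chi(Q)=\sum_{G\subset Q}u_\chi(G)\,h_Q(G;\LL). \]
The formula now follows from Lemma \ref{lem:IH} (ii) over $K$ and the
definition of $l_P$.

If $d\nmid m_G$, then $e_\chi(G)=0$. If $d\mid m_G$ and $\dim G>0$, then
$\mu_d$ acts freely on $Z_G$. As its order is prime to $p$, the class
$[Z_G]$ is a multiple of the regular representation of $\mu_d$
\cite[Section 3]{DeLu}. So $e_\chi(G)$ has the same dimension as the class
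\eqref{eq:e} of $W_G$. This is the volume of $G$ for the lattice $M_G^1$,
namely $\Vol(G)/m_G$. The same value is obtained directly when
$\dim G\leq0$. By \eqref{eq:u} the dimension of $u_\chi(F)$ is $c_d(F)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{th:jordan}}]
We first check that the monodromy filtration on $H(f)$, centered at
$n-1$, is its filtration by Frobenius weights. This is clear for $n=1$.
For $n\geq2$ the variety $\cY_K$ is a smooth, geometrically connected
hypersurface in a smooth projective toric variety. Its cohomology has
this property by \cite[Theorem 9.6]{Sch} if $\mathrm{char}\,K=0$, and by
\cite{De1} and \cite{Ito} otherwise.

The map $\cY_K\to\overline Y$ is a projective resolution. By the
decomposition theorem, $IH^{n-1}(\overline Y)$ is a direct summand of
$H^{n-1}(\cY_K)$. The projector can be chosen canonically from a
relatively ample class \cite{De2}, and then it commutes with the Galois
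group. By the hard Lefschetz theorem on $X_P$, the Gysin map provides an
equivariant left inverse of $IH^{n-1}(X_P)\to IH^{n-1}(\overline Y)$. Thus
$H(f)$ is a Galois direct summand of $H^{n-1}(\cY_K)$, and the property
passes to $H(f)$ and to $H(f)_\chi$.

Let $w_i$ be the dimension of the part of weight $i$ of $H(f)_\chi$. A
Jordan block of size $m$ occupies the weights
$n-m,n-m+2,\dots,n+m-2$. So the number of such blocks is
$w_{n-m}-w_{n-m-2}$. By Theorem \ref{th:tame} we have
$\sum_iw_is^{i+2}=\Theta_d(s)$, and the assertion follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{th:artin}}]
The dimension and the Swan conductor are additive and unchanged by Tate
twists. For the class $e(Q)$ of $f_Q$ they are $\Vol(Q)$ and, by Theorem
\ref{th:swan}, $\delta(f_Q)$. By Lemma \ref{lem:IH} (ii), the sum over $Q$
in the statement is $\dim H(f)+\Sw\,H(f)$. The dimension of $H(f)^I$ is
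the total number of Jordan blocks for $\chi=1$. By Theorem
\ref{th:jordan} this is $\theta_{n+1}+\theta_n$.
\end{proof}

\begin{remark}
(i) For $\chi=1$ no extension of $K$ was needed. The Frobenius eigenvalues
on $H(f)^I$ are the terms of weight at most $n-1$ in $(1-\LL)[H(f)]_1$. So
Theorem \ref{th:tame} expresses the local $L$-factor of $H(f)$ through
the varieties $W_F$ over $k$.

(ii) Suppose that $d$ divides no $m_F$ with
$\emptyset\neq F\subset\partial P$. This is the condition
$\lambda\notin R_f$ of \cite{ST}. By Proposition \ref{prop:nearby} and
Lemma \ref{lem:IH} (i), the cohomology of the boundary strata of
$\overline Y$ then has no $\chi$-part. Hence
$H(f)_\chi=H^{n-1}_c(Y)_\chi$, and Theorem \ref{th:jordan} describes the
monodromy of $Y$ itself.
\end{remark}

\begin{corollary}
Let $q_F$ be the largest power of $p$ dividing $m_F$. The codimension of
the $I^w$-invariants in $H^{n-1}_c(Y)$ is
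\[ \sum_{\dim F=n}\Vol(F)\bigl(1-q_F^{-1}\bigr). \]
In particular $\delta(f)\geq0$, with equality if and only if $p$ divides
no $m_F$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:nearby}, the dimension of $(-1)^{n-1}[Y]_\chi$ is
the sum of $\Vol(F)/m_F$ over the $n$-dimensional cells with $d\mid m_F$.
Exactly $m_F/q_F$ characters of $I/I^w$ have order dividing $m_F$. We sum
over $\chi$ and compare with the dimension $\Vol(P)$ of $(-1)^{n-1}[Y]$.
This gives the codimension, since the other degrees are unramified. The
last assertion follows from Theorem \ref{th:swan}, because $m_G\mid m_F$
for $G\prec F$.
\end{proof}

\begin{example}
Let $\mathrm{char}\,K=0$ and $f=y^2-x^3-\pi$. By Example \ref{ex:1} (ii)
we have $\delta(f)=6v(6)$, and the three edges give $2v(2)$, $3v(3)$ and
$0$. Moreover $\Theta_1=0$. Theorem \ref{th:artin} gives the conductor
$2+4v(2)+3v(3)$. This agrees with Ogg's formula for a curve of type II
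with discriminant $-432\pi^2$.
\end{example}

\section{Conductors of families of projective hypersurfaces and of
complete intersections}\label{sec:5}

Let $\Phi\in K[x_0,\dots,x_n]$ be a form of degree $e\geq2$ in which every
$x_i^e$ occurs, and put $f=\Phi(1,x_1,\dots,x_n)$. The non-empty faces
$P_J$ of the simplex $P$ correspond to the non-empty subsets
$J\subset\{0,\dots,n\}$. On $P_J$ we use the Lebesgue measure for which
the lattice has covolume one; a vertex has mass one. We normalize the
discriminant $\Disc$ to be a primitive polynomial with integer
coefficients.

\begin{theorem}
Assume that $f$ is sch\"on, and let $\overline Y=\{\Phi=0\}\subset\PP^n$.
Then
\[ \Sw\,H^{n-1}(\overline Y)=v(\Disc\,\Phi)
-\sum_{J\neq\emptyset}(-1)^{n+1-|J|}\,|J|!\int_{P_J}\nu. \]
\end{theorem}

\begin{proof}
Let $\Phi_J$ be the restriction of $\Phi$ to the variables in $J$. For
$|J|=1$ its discriminant is its coefficient. By
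\cite[Chapter 10, Theorem 1.2]{GKZ}, the polynomial $E(f_{P_J})$ is an
integer multiple of $\prod_{\emptyset\ne J'\subset J}\Disc\,\Phi_{J'}$. The
multiple is $\pm1$, since by Bertini's theorem a general form is
non-degenerate in every characteristic. M\"obius inversion gives
\[ v(\Disc\,\Phi)=\sum_{J\neq\emptyset}(-1)^{n+1-|J|}\,v(E(f_{P_J})), \]
where $E$ of a monomial is its coefficient. All $g$-polynomials of a
simplex are $1$. So Lemma \ref{lem:IH} (ii) and Theorem \ref{th:swan} give
$\Sw\,H^{n-1}(\overline Y)=\sum_J(-1)^{n+1-|J|}\delta(f_{P_J})$. The
assertion follows from these two equalities.
\end{proof}

Finally we use the Cayley trick, as in \cite{DK} and \cite{ST}. Let
$f_1,\dots,f_r$ be Laurent polynomials on $T=\Gm^n$, and let $Y\subset T$
be their common zero locus. For $\emptyset\neq J\subset\{1,\dots,r\}$ let
$T_J\subset\PP^{r-1}$ be the torus on which exactly the coordinates $y_j$
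with $j\in J$ are non-zero. After dividing by one $y_j$, we regard
$f_J=\sum_{j\in J}y_jf_j$ as a Laurent polynomial on $T\times T_J$. We call
the system sch\"on if every $f_J$ satisfies conditions (a) and (b) of
Definition \ref{def:schon}. If the Newton polytope of $f_J$ has dimension
less than $n+|J|-1$, we put $\delta(f_J)=0$.

\begin{theorem}
For a sch\"on system we have
\[ \sum_j(-1)^j\,\Sw\,H^j_c(Y)=\sum_{J\neq\emptyset}(-1)^{n+|J|}\delta(f_J). \]
If $\mathrm{char}\,K=0$ and all $f_j$ have $n$-dimensional Newton polytopes,
then only the degree $j=n-r$ contributes to the left-hand side.
\end{theorem}

\begin{proof}
Let $Z\subset T\times\PP^{r-1}$ be defined by $\sum y_jf_j=0$. It is a
$\PP^{r-1}$-bundle over $Y$ and a $\PP^{r-2}$-bundle over $T\setminus Y$.
Hence $[Z]=[T][\PP^{r-2}]+\LL^{r-1}[Y]$ and $\Sw(Z)=\Sw(Y)$.

The variety $Z$ is the disjoint union of the hypersurfaces
$\{f_J=0\}\subset T\times T_J$. If the Newton polytope of $f_J$ has full
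dimension, Theorem \ref{th:swan} shows that this piece contributes
$(-1)^{n+|J|}\delta(f_J)$. Otherwise the piece is a product with $\Gm$ and
contributes $0$. This proves the formula.

Under the last hypothesis, $H^j_c(Y)$ vanishes for $j<n-r$, and for
$j>n-r$ the Gysin map identifies it with a Tate twist of $H^{j+2r}_c(T)$
\cite[Theorem 6.4]{DK}. These groups are unramified.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} V. Batyrev and L. Borisov, Mirror duality and
string-theoretic Hodge numbers, Invent. Math. 126 (1996).

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux
pervers, Ast\'erisque 100 (1982).

\bibitem{Bl} S. Bloch, Cycles on arithmetic schemes and Euler
characteristics of curves, Proc. Sympos. Pure Math. 46, Part 2 (1987).

\bibitem{BPS} J. I. Burgos Gil, P. Philippon and M. Sombra, Arithmetic
geometry of toric varieties. Metrics, measures and heights,
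Ast\'erisque 360 (2014).

\bibitem{DK} V. Danilov and A. Khovanskii, Newton polyhedra and an
algorithm for computing Hodge--Deligne numbers, Math. USSR Izv. 29
(1987).

\bibitem{De1} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52
(1980).

\bibitem{De2} P. Deligne, D\'ecompositions dans la cat\'egorie
d\'eriv\'ee, Proc. Sympos. Pure Math. 55, Part 1 (1994).

\bibitem{DeLu} P. Deligne and G. Lusztig, Representations of reductive
groups over finite fields, Ann. of Math. 103 (1976).

\bibitem{DL} J. Denef and F. Loeser, Weights of exponential sums,
intersection cohomology, and Newton polyhedra, Invent. Math. 106 (1991).

\bibitem{Do} T. Dokchitser, Models of curves over discrete valuation
rings, Duke Math. J. 170 (2021).

\bibitem{DDMM} T. Dokchitser, V. Dokchitser, C. Maistret and A. Morgan,
Arithmetic of hyperelliptic curves over local fields, Math. Ann. 385
(2023).

\bibitem{Fi} K.-H. Fieseler, Rational intersection cohomology of
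projective toric varieties, J. Reine Angew. Math. 413 (1991).

\bibitem{Fu} K. Fujiwara, A proof of the absolute purity conjecture
(after Gabber), Adv. Stud. Pure Math. 36 (2002).

\bibitem{GKZ} I. Gelfand, M. Kapranov and A. Zelevinsky, Discriminants,
resultants, and multidimensional determinants, Birkh\"auser, 1994.

\bibitem{Ito} T. Ito, Weight-monodromy conjecture over equal
characteristic local fields, Amer. J. Math. 127 (2005).

\bibitem{KaSa} K. Kato and Takeshi Saito, On the conductor formula of
Bloch, Publ. Math. IH\'ES 100 (2004).

\bibitem{KaSt} E. Katz and A. Stapledon, Local $h$-polynomials,
invariants of subdivisions, and mixed Ehrhart theory, Adv. Math. 286
(2016).

\bibitem{OSS} A. Obus, P. Srinivasan and C. Stewart,
Conductor-discriminant inequality for tamely ramified cyclic covers I,
arXiv:2609.20553.

\bibitem{Ogg} A. Ogg, Elliptic curves and wild ramification, Amer. J.
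Math. 89 (1967).

\bibitem{ST} Takahiro Saito and K. Takeuchi, On the monodromies and the
limit mixed Hodge structures of families of algebraic varieties,
Michigan Math. J. 73 (2023).

\bibitem{Sa} Takeshi Saito, Conductor, discriminant, and the Noether
formula of arithmetic surfaces, Duke Math. J. 57 (1988).

\bibitem{Sch} P. Scholze, Perfectoid spaces, Publ. Math. IH\'ES 116
(2012).

\bibitem{Stan} R. Stanley, Subdivisions and local $h$-vectors, J. Amer.
Math. Soc. 5 (1992).

\bibitem{Stap} A. Stapledon, Formulas for monodromy, Res. Math. Sci. 4
(2017).

\end{thebibliography}
\end{document}
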